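# The rational cohomology of $\operatorname{Sp}_{2n}(\mathbb Z)$ in degrees close to $n^2-n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng proved that the rational cohomology of $\operatorname{Sp}_{2n}(\mathbb Z)$ vanishes above degree $n^2-n$, extending the codimension-1 theorem of Brück–Patzt–Sroka. We study the degrees $n^2-n-k$ for fixed $k\ge0$ and all $n$. For $k\le4$ we compute the Betti numbers: they vanish for $k=1,3$ and are Padovan numbers for $k=0,2,4$. This is exactly the range in which only trivial Hecke eigenvalues occur. For every $k$, we show that the Betti numbers have a rational generating function and determine their order of growth.

## 1 Introduction

The group $\operatorname{Sp}_{2n}(\mathbb Z)$ has virtual cohomological dimension $n^2$ [BS]. Brück–Patzt–Sroka [BPS] showed that its rational cohomology is zero in degree $n^2-1$ for $n\geq2$, and asked whether it is zero in every degree above $n^2-n$. Deng [D2] has now proved this. The present article is about the cohomology that begins at this threshold. Put
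$$b_k(n)=\dim H^{n^2-n-k}(\operatorname{Sp}_{2n}(\mathbb Z);\mathbb Q)=\dim H_c^{2n+k}(\mathcal A_n;\mathbb Q),$$
where $\mathcal A_n$ is the moduli stack of principally polarised abelian $n$-folds. Deng's theorem says that $b_k(n)=0$ for $k<0$. For $k\ge0$, lower bounds were obtained in [BCGP, PP]. Our first result computes five diagonals.

**Theorem A.** *Define $a_0=a_1=a_2=1$, $a_n=a_{n-2}+a_{n-3}$ for $n\ge3$, and $a_n=0$ for $n<0$. For all $n\ge0$,*
$$b_0(n)=a_n,\quad b_1(n)=0,\quad b_2(n)=a_{n-2},\quad b_3(n)=0,\quad b_4(n)=a_{n-3}.$$
*In these degrees, the only Hecke eigenvalues are those of the trivial representation. This fails for $k=5$: eigenvalues built from Ramanujan's $\Delta$ occur in $H^{51}(\operatorname{Sp}_{16}(\mathbb Z);\mathbb C)$.*

The vanishing of $b_1$ answers a question of Brown–Chan–Galatius–Payne [BCGP]. Our second result covers every $k$. Let $\beta=1.3247\ldots$ be the real root of $x^3-x-1$.

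**Theorem B.** *If $k$ is not of the form $2i+5j$ with $i,j\ge0$, that is, if $k<0$ or $k\in\{1,3\}$, then $b_k(n)=0$ for all $n$. Otherwise, let $d$ be the largest $j$ in such an expression. There are $Q_k\in\mathbb Z[t]$ and $c_k>0$ with*
$$\sum_{n\ge0}b_k(n)t^n=\frac{Q_k(t)}{(1-t^2-t^3)^{d+1}}\qquad\text{and}\qquad b_k(n)\sim c_k\,n^d\beta^n .$$

### 1.1 The Poincaré series

Both theorems follow from one formula. Set
$$\Omega=\sum_{i\ge1}t^{2i+1}\prod_{j=1}^{i-1}(1+q^{4j+1}),\qquad \Lambda=1+\sum_{h\ge1}t^h\prod_{j=1}^{h-1}(1+q^{2j}).$$

**Theorem C.** *There are series $K_0\in q^6\,\mathbb Z[t][[q]]$ and $K\in q^{10}\,\mathbb Z[t][[q]]$ with non-negative coefficients such that*
$$\sum_{n,k}b_k(n)t^nq^k=\frac{\Lambda+(1+t/q)K_0}{1-\Omega-(1+t/q)K}.$$
*The trivial Hecke eigenvalues contribute $\Lambda/(1-\Omega)$. The coefficient of $t^7q^6$ in $K_0$ is non-zero.*

The series $K$ and $K_0$ record the contribution of cusp forms. The substance of the theorem is that they are divisible by these powers of $q$, and that each of their $q$-coefficients is a polynomial in $t$. We do not compute these polynomials, so $Q_k$ and $c_k$ are not explicit for $k\ge5$.

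### 1.2 Diagrams and gaps

A system of Hecke eigenvalues can be drawn on the points $-n,\dots,n$. Cusp forms appear as arcs, and characters appear as fixed points, which form intervals that we call *gaps*. Franke's filtration gives a degree bound for each diagram, but it is too weak even for Deng's theorem.

The main step is to regroup the filtration so that each gap becomes a separate factor of an induced module. This exhibits cancellation inside all gaps at once, including those beneath arcs. Central zeros of $L$-functions obstruct the regrouping, at a bounded cost each. The gap at the origin requires a separate argument with Klingen Eisenstein series.

### 1.3 Connection to other work

The closest work is Deng's [D1, D2]. He also uses Franke's theorem, groups inducing factors by constant terms, and applies the classification of Chenevier–Lannes. These ingredients of our argument should be credited to him. The case $k<0$ of Theorem B is his theorem, which we reprove along the way.

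The summand with trivial Hecke eigenvalues was studied by Franke [F2], and his complex of compact duals is analysed in [D2, §2.2]. The series $\Omega$ counts the canonical forms of [BCGP]. We need this summand with a sign twist and include a proof, but claim no novelty for its description. Ji–Payne [JP] computed the cohomology of $\mathcal A_4$ and $\mathcal A_5$.

Pal–Payne [PP] proved $\liminf_n b_k(n)^{1/n}\ge\beta$ for non-negative $k\ne1,3$. They also showed that $\dim\operatorname{Gr}^W_{2(n-i)}H_c^{2n}(\mathcal A_n)$, for $0\le i\le n$, is at least the number of words of degree $i$ in letters of degrees $3,5,7,\dots$. These numbers add up to $a_n$. By Theorem A, all these bounds are equalities and no other weights occur.

Like [CPT], we use Arthur's endoscopic classification. Our results inherit its status, which is described in the introduction of [CPT].

### 1.4 Structure of the paper

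Section 2 collects the results we quote. Section 3 introduces diagrams and their filtration, which Section 4 regroups. Section 5 treats single gaps, and Section 6 combines the resulting estimates. Sections 7 to 9 prove Theorems C, B and A. A reader who accepts Theorem C can go directly to Section 8.

## 2 Preliminaries

### 2.1 Automorphic cohomology

All automorphic forms are $K_\infty$-finite and of level one. Parabolic induction is normalised and written $X_1\times\dots\times X_r\rtimes Y$. Let $\mathsf F$ be the space of forms on $\operatorname{Sp}_{2n}$ with generalised infinitesimal character $\rho=(n,\dots,1)$. By [F1, Theorem 18], its $(\mathfrak g,K_\infty)$-cohomology is $H^*(\operatorname{Sp}_{2n}(\mathbb Z);\mathbb C)$.

Let $P=MN$ be a standard parabolic subgroup. An infinitesimal character of $M$ in the Weyl orbit of $\rho$ is a sequence $\nu=(U_1,\dots,U_r;U_0)$ such that
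$$U_1,\ \dots,\ U_r,\quad U_0\cup\{0\}\cup-U_0,\quad -U_r,\ \dots,\ -U_1\tag{2.1}$$
partition $Z_n=\{-n,\dots,n\}$. With $e_{-a}=-e_a$, the roots of $N$ are the $e_a-e_{a'}$ with $a,a'\neq0$ and $a$ in an earlier set than $a'$. Call such a root *inverted* if $a<a'$, and let $\operatorname{inv}(\nu)$ be the number of inverted roots.

By Kostant's theorem, one constituent $V_\nu$ of $H^*(\mathfrak n;\mathbb C)\otimes\delta_P^{1/2}$ has infinitesimal character $-\nu$. It lies in degree $\dim\mathfrak n-\operatorname{inv}(\nu)$. For an $(\mathfrak m,K_M)$-module $X$ with generalised infinitesimal character $\nu$, put
$$C^j(X)=H^{\dim(\mathfrak m/\mathfrak k_M)-j}(\mathfrak m,K_M;X\otimes V_\nu)^\vee,\qquad \operatorname{cod}X=\inf\{j\mid C^j(X)\ne0\}.$$
We call $j$ the *codegree* and use the same notation for each factor of $M$. Then $C^j(\mathsf F)\cong H^j_c(\mathcal A_n;\mathbb C)$, the Künneth formula holds, and by [BW, III.3.3],
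$$C^j(\operatorname{Ind}X)\cong C^{j-\operatorname{inv}(\nu)}(X).\tag{2.2}$$
An exact sequence $0\to X'\to X\to X''\to0$ gives exact sequences $C^j(X'')\to C^j(X)\to C^j(X')\to C^{j+1}(X'')$.

For a module $X$ of $\operatorname{GL}_m$, write $X^+=X\otimes\mathbb C[\log|\det|]$. Its cohomology is the $(\mathfrak{sl}_m,\operatorname O(m))$-cohomology of $X$, so the centre adds $1$ to the codegree.

Suppose that $U_i$ is an interval of $m$ integers and $X$ is the corresponding power of $|\det|$. Then
$$C^j(X^+)\cong H^{j-1}(\operatorname{SU}(m)/\operatorname{SO}(m))^{\eta},\tag{2.3}$$
the subspace on which $\operatorname O(m)$ acts by $\det^\eta$. Here the *parity* $\eta\in\mathbb Z/2$ is the number of inverted short roots that involve $e_a$, for any fixed $a\in U_i$. Indeed, the relevant weight in $H^*(\mathfrak n;\mathbb C)$ is minus the sum of the non-inverted roots. The sum of all roots of $N$ has $e_a$-coefficient $m-1$ modulo $2$, and the orientation character is $\det^{m-1}$.

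### 2.2 Pieces

A *piece* of rank $m$ and centre $c$ is a pair $(\pi,c)$ with the following properties. The representation $\pi$ is cuspidal of level one on $\operatorname{PGL}_m$, and the infinitesimal character of $\pi|\det|^c$ consists of $m$ distinct integers, the *points* of the piece. Pieces of rank one are called *trivial*.

By [Cl, Lemme 4.9], the points are $c\pm w_i/2$ with $w_1>\dots>w_u>0$ and $u=\lfloor m/2\rfloor$, together with $c$ if $m$ is odd. The archimedean component is induced from the discrete series $D_{c+w_i/2,\,c-w_i/2}$ of $\operatorname{GL}_2(\mathbb R)$ and, for odd $m$, a character. We use three facts.

**(P1)** By [CL, Theorem F], a non-trivial piece has $w_1\ge11$. In rank 2, either $w_1=11$ and $\pi=\Delta$, or $w_1=15$, or $w_1\ge17$. If $m\ge3$ and $w_1\le22$, then $(m;w_1,\dots)$ is $(3;22)$, $(4;19,7)$, $(4;21,5)$, $(4;21,9)$ or $(4;21,13)$.

**(P2)** If $c=0$ and $m$ is even, then $4\mid m$. Indeed, all $w_i$ are then even, so the central character of $\pi_\infty$ is $\operatorname{sgn}^u$.

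**(P3)** Let $m$ be even and let $L(s,\pi)$ be the finite $L$-function, which is entire. If $s\in\frac12\mathbb Z$, $s>-w_u/2$ and $s\neq\frac12$, then $L(s,\pi)\ne0$. This follows from [JS1] and the functional equation. If $m=2$ and $w_1\in\{11,15\}$, then also $L(\frac12,\pi)\neq0$, because $\Delta$ and $\Delta E_4$ are positive on the imaginary axis.

### 2.3 The discrete spectrum

A *chain* is a sequence of pieces $(\pi,c),(\pi,c-1),\dots,(\pi,c-d+1)$ with disjoint sets of points. Its points form $m$ intervals of length $d$, and its centre is the mean of the centres of its pieces. A chain with centre $0$ is written $\pi[d]$, or $[d]$ if $\pi$ is trivial.

Up to twist, the discrete spectrum of $\operatorname{GL}_N$ with regular integral infinitesimal character consists of one Speh representation for each chain [MW1]. That of $\operatorname{Sp}_{2h}$ with infinitesimal character $U_0$ is a sum of spaces $\Pi_\psi$, possibly zero. Here $\psi=\bigoplus\pi_i[d_i]$ runs through the sets of chains whose points partition $U_0\cup\{0\}\cup-U_0$ [Ar, AMR].

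In both cases the archimedean components are modules $A_{\mathfrak q}(\lambda)$. The simple roots of the Levi subgroup $L$ of $\mathfrak q$ join consecutive points of the same interval. In the symplectic case,
$$L=\operatorname{Sp}_{2r}(\mathbb R)\times\prod\operatorname U(p_i,q_i),$$
where $[-r,r]$ is the central interval and the $p_i+q_i$ are the lengths of the positive intervals. By [VZ], the cohomology of $A_{\mathfrak q}(\lambda)$ is that of the compact dual of $L$, shifted by $R=\dim(\mathfrak u\cap\mathfrak p)$. It satisfies Poincaré duality.

We need the multiplicities for $\psi=[2r+1]\oplus\psi'$ in three cases:

(i) $\psi'=\pi[2]$ with $\pi$ of rank 2;

(ii) $\psi'=\pi[1]$ with $\pi$ of rank 4;

(iii) $\psi'=\Delta[4]$.

Put $p=\sum p_i$ and $q=\sum q_i$, and call $A_{\mathfrak q}(\lambda)$ *balanced* if $p=q$. Arthur's multiplicity formula ([Ar, Theorem 1.5.2], [AMR], [Ta, §4.2]) says here that $\Pi_\psi$ is the multiplicity-free sum of the members with
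$$(-1)^{(p-q)/2}=\varepsilon(\tfrac12,\pi)^{\min(d,2r+1)},$$
where the right-hand side is $1$ in case (ii). This gives the following.

**Lemma 2.1.** *In case (i), assume $r\ge1$ or $L(\frac12,\pi)\ne0$. In cases (i) and (ii), $\Pi_\psi$ is the sum of the balanced members, and their cohomology has total dimension $2\cdot2^r$. In case (iii), $\Pi_\psi$ consists of one balanced member and of the members with $\operatorname U(4,0)$ and $\operatorname U(0,4)$. Their cohomologies have dimensions $6\cdot2^r$, $2^r$ and $2^r$.*

## 3 Diagrams and the link filtration

In this section we rewrite Franke's filtration in combinatorial terms. Everything applies equally to the factors of a Levi subgroup. For a general linear factor, one omits mirror images and the symplectic block.

### 3.1 Diagrams

**Definition 3.1.** A *diagram* is a set of pieces that is stable under the mirror map $(\pi,c)\mapsto(\pi^\vee,-c)$ and whose points partition $Z_n$. A *link* is a pair $(\pi,c),(\pi,c-1)$ of its pieces with $c\ge\frac12$. We identify a link with its mirror image. The link between trivial points $j$ and $j-1$ is denoted $x_j$.

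A set $S$ of links joins the pieces into chains, called *blocks*. The blocks with centre $0$ form a parameter $\psi_S$. Order the blocks $X_1,\dots,X_r$ of positive centre by decreasing centre, breaking ties by a rule fixed once and for all. This defines a parabolic subgroup $P_S$, an infinitesimal character $\nu_S$ and a module
$$\operatorname{gr}_S=X_1^+\times\dots\times X_r^+\rtimes\Pi_{\psi_S},$$
where $X_i$ also denotes the Speh representation.

Let $E_S$ be the span of the Laurent coefficients, at the point $\nu_S$, of the Eisenstein series induced from $X_1\otimes\dots\otimes X_r\otimes\Pi_{\psi_S}$. Let $c_S$ be the $\nu_S$-component of the constant term along $P_S$. Since $\rho$ is regular, only one Weyl element contributes to it, and $c_S(E_S)=\operatorname{gr}_S$.

Regularity also makes the colimits in [F1, Theorem 14] direct sums. That theorem and [JS2] therefore give the following. The space $\mathsf F$ is the direct sum of generalised Hecke eigenspaces $\mathsf F_{\mathcal D}$ indexed by diagrams. There are linear sections $\operatorname{MV}_S\colon\operatorname{gr}_S\to E_S$ of $c_S$ such that, as vector spaces,
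$$\mathsf F_{\mathcal D}=\bigoplus_S\operatorname{MV}_S(\operatorname{gr}_S).\tag{3.1}$$

### 3.2 Open and closed links

Fix a diagram and drop it from the notation. Given a link $x$, let $a$ be the largest point of its upper piece. We say that $\nu$ *opens* $x$ if $a$ lies in an earlier set of (2.1) than $a-1$. Thus $\nu_S$ opens exactly the links outside $S$. A form *closes* $x$ if every component of its constant terms that opens $x$ is zero.

**Lemma 3.2.** *Every element of $E_S$ closes all links in $S$.*

*Proof.* Let $x\in S$, and let $\xi$ be the simple root joining $a$ and $a-1$ (the long simple root if $a=1$). It is a root of the group $L$ of the block containing $x$. Hence it lies in the $\tau$-invariant of that block: translation to the $\xi$-wall kills the block [Vo, Chapter 7]. This property passes to parabolic induction, subquotients and extensions, so it holds for $E_S$.

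A non-zero constant term opening $x$ would give a composition factor $Y$ of $E_S$ whose zeroth homology along the Borel subalgebra's nilradical has a weight opening $x$. The simple highest weight module attached to this weight is annihilated by the annihilator of $Y$, so it also has $\xi$ in its $\tau$-invariant. This forces $a$ and $a-1$ to appear in the same order as in the exponent $-\rho$ of the trivial representation. That order does not open $x$. ∎

Let $\mathsf F_T$ be the module of forms that close all links in $T$. For disjoint sets of links $T$ and $U$, put
$$\mathsf F[T,U]=\mathsf F_T\Big/\sum_{x\in U}\mathsf F_{T\cup\{x\}}.$$
We call the links in $T$ *closed* and those in $U$ *open*.

**Proposition 3.3.** *We have $\mathsf F_T=\bigoplus_{S\supseteq T}\operatorname{MV}_S(\operatorname{gr}_S)$. Hence $\mathsf F[T,U]$ is filtered by the $\operatorname{gr}_S$ with $T\subseteq S$ and $S\cap U=\emptyset$, and for $x\notin T\cup U$ there is an exact sequence*
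$$0\to\mathsf F[T\cup\{x\},U]\to\mathsf F[T,U]\to\mathsf F[T,U\cup\{x\}]\to0.\tag{3.2}$$

*Proof.* Lemma 3.2 gives one inclusion. It also shows that $c_S(E_{S'})=0$ unless $S'\subseteq S$. Decompose $F\in\mathsf F_T$ as $\sum F_S$ by (3.1), and let $S$ be minimal with $F_S\ne0$. Then $c_S(F)=c_S(F_S)\ne0$. So $\nu_S$ opens no link of $T$, which means $T\subseteq S$. The remaining claims follow, with $c_S$ identifying the graded pieces. ∎

### 3.3 Arcs and degrees

Let $\theta$ be the involution of $Z_n$ that reflects the points of each piece in its centre. Its two-element orbits are the *arcs*. The *depth* $\delta(j)$ of a trivial point is the number of arcs passing over it. Viewing $\theta$ as an element of the Weyl group, put
$$\ell=\tfrac12\big(\operatorname{length}(\theta)+\operatorname{rank}(1-\theta)\big).$$
Define $\ell(X_i)$ and $\ell(\psi_S)$ in the same way for the factors of the Levi subgroup.

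**Lemma 3.4.** *For every $S$, the following hold.*

1. *$\ell=\operatorname{inv}(\nu_S)+\sum_i\ell(X_i)+\ell(\psi_S)$.*
2. *The parity of a trivial block $X_i$ is the depth of its points.*
3. *$\operatorname{cod}X_i^+\ge\ell(X_i)+1$ and $\operatorname{cod}\Pi_{\psi_S}\ge\ell(\psi_S)$.*

*Proof.* Let $\theta'$ reflect each block in its centre. The points $\theta a$ and $\theta'a$ lie in the same interval of the block. So if $a$ lies in an earlier set of (2.1) than $a'$, then $\theta a-\theta a'$ and $\theta'a-\theta'a'$ have the same sign. Moreover, $(a-a')+(\theta'a-\theta'a')$ is twice a difference of centres and is non-negative.

Thus a root of $N$ and its image under $\theta$ are never both inverted. Each inverted root therefore accounts for exactly two inversions of $\theta$, and all inversions outside the Levi subgroup arise in this way. This proves the first item. For a trivial point $j$, the $\theta$-orbits of short roots that involve $e_j$ and contain an inverted root correspond to the arcs over $j$. This proves the second.

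For a Speh block with parameters $m$ and $d$,
$$\ell=\tfrac12\Big(\tbinom{md}2-m\tbinom d2+\lfloor m/2\rfloor d\Big)=R.$$
For the symplectic block, with positive intervals of lengths $d_i$,
$$\ell=\tbinom{h+1}2-\tbinom{r+1}2-\sum\lfloor d_i^2/4\rfloor .$$
The number $R$ is given by the same formula with $p_iq_i$ in place of $\lfloor d_i^2/4\rfloor$. This proves the third item. ∎

Give a point $a$ strictly under an arc $\alpha$ the weight $0$ if it is an endpoint of $-\alpha$, the weight $\frac12$ if it is an endpoint of another arc crossing $\alpha$, and the weight $1$ otherwise. Let $\operatorname{wt}(\alpha)$ be $1$ plus the sum of these weights. Then
$$\ell=\tfrac12\sum_\alpha\operatorname{wt}(\alpha).\tag{3.3}$$
To see this, count the inversions of $\theta$ as a permutation of $Z_n$. There is one for each arc, two for each crossing pair, four for each nested pair, and two for each fixed point under an arc. The total equals $2\operatorname{length}(\theta)+\#\{a>0\mid\theta a<0\}$. Finally, $\operatorname{rank}(1-\theta)$ is the number of arcs up to mirror image.

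## 4 Regrouping the filtration

The aim of this section is to write subquotients of $\mathsf F$ as induced modules in which the trivial points form separate factors.

Let $Q$ be a parabolic subgroup, and let $\nu$ distribute the pieces over the factors of its Levi subgroup, with only positive centres in the general linear factors. Assume that $\nu$ opens the links in $U$ and that every other link lies inside one factor. For $S$ disjoint from $U$, let $\nu'_S$ be obtained by sorting the blocks within each factor.

**Lemma 4.1.** *Suppose that the global intertwining operator from $\nu_S$ to $\nu_S'$ is holomorphic and invertible at $\nu_S$, for all $S\supseteq T$ disjoint from $U$. Then the constant term along $Q$ gives an isomorphism*
$$\mathsf F[T,U]\cong\operatorname{Ind}_Q\Big(\bigotimes_i\mathsf F_i[T,\emptyset]\Big),$$
*where the $\mathsf F_i$ belong to the diagrams of the factors. This applies in particular if $\nu_S'=\nu_S$ for all such $S$.*

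*Proof.* The $\nu$-component of the constant term kills $\mathsf F_{\{x\}}$ for $x\in U$. By transitivity of constant terms, it respects the filtrations of Proposition 3.3.

The graded piece $S$ of the target is detected by the $\nu'_S$-component of the constant term. For an Eisenstein series induced from a section $f$, this component is the image of $f$ under the intertwining operator, since only one Weyl element contributes [MW2, II.1.7]. So the map on graded pieces is this operator, which is an isomorphism. ∎

Write $\chi_s=|\cdot|^s$. Standard intertwining operators are functorial in the inducing representation, so their holomorphy passes to subquotients.

**Lemma 4.2.** *Let $a>j>a'$ be integers. The standard operators between $\chi_s\times D_{a,a'}$ and $D_{a,a'}\times\chi_s$ for $\operatorname{GL}_3(\mathbb R)$ are holomorphic at $s=j$, in both directions.*

*Proof.* The representation $D_{a,a'}$ embeds in $\operatorname{sgn}^\epsilon\chi_a\times\operatorname{sgn}^{\epsilon'}\chi_{a'}$, and only $\epsilon+\epsilon'$ is prescribed. Each operator is then the restriction of a product of two operators for $\operatorname{GL}_2(\mathbb R)$. One of these has positive exponent and converges. The other belongs to a character $\operatorname{sgn}^\kappa\chi_z$ with $z$ a negative integer, and can have a pole only if $z+\kappa$ is even. Choose $\epsilon$ so that $z+\kappa$ is odd. ∎

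**Definition 4.3.** A link $x_j$ is *special* if the diagram contains a piece $(\pi,j-\frac12)$ with $L(\frac12,\pi)=0$. We then call this piece special as well.

**Proposition 4.4.** *Suppose that $T\cup U$ contains all non-trivial links and all special links. Let $S_0$ be the complement of $U$. Then the conclusion of Lemma 4.1 holds for $Q=P_{S_0}$ and $\nu=\nu_{S_0}$.*

*Proof.* The orders $\nu_S$ and $\nu'_S$ can differ only on pairs consisting of a trivial block $B=[a,b]$ and a non-trivial block $X$. Let $I$ be the trivial block of $S_0$ containing $B$; it may be the one centred at $0$.

If $B$ and $X$ are interchanged, the centre of $X$ lies in the closed interval between the centres of $B$ and $I$. As $I$ contains no point of $X$, the pieces $(\pi,c_i)$ of $X$ have even rank and all their arcs pass over $I$. By Lemma 4.2, the archimedean operators that interchange $B$ and $X$ are holomorphic in both directions.

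By the Gindikin–Karpelevich formula, the finite places contribute the two factors
$$\prod_i\frac{L(a-c_i+z,\pi^\vee)}{L(b+1-c_i+z,\pi^\vee)}\qquad\text{and}\qquad\prod_i\frac{L(c_i-b+z,\pi)}{L(c_i-a+1+z,\pi)}.$$
By (P3), these are units at $z=0$ unless $L(\frac12,\pi)=0$ and exactly one of $a-\frac12$ and $b+\frac12$ is among the $c_i$.

Suppose that this happens for $a-\frac12$. The link $x_a$, if it exists, is special and not in $S$, so it lies in $U$. Hence $a=\min I$, and the centre of $B$ is at most that of $I$. The $c_i$ are consecutive, contain $a-\frac12$ and omit $b+\frac12$. So the centre of $X$ is strictly smaller than that of $B$, which is a contradiction. The case of $b+\frac12$ is symmetric.

Both global operators are therefore holomorphic, and they are inverse to each other. ∎

## 5 The cohomology of a gap

### 5.1 Trivial diagrams

Let $\mathsf T_m$ be the space of forms on $\operatorname{GL}_m$ whose diagram is an interval of trivial points. Let $\mathsf J_m$ be the space for the trivial diagram of $\operatorname{Sp}_{2m}$. A class of codegree $j$ in rank $m$ has *excess* $j-2m$, and we record it by the monomial $t^mq^{j-2m}$.

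We recall the cohomology of the compact duals [F2]. For $\operatorname{GL}_m$ and parity $0$, it is the exterior algebra on classes $\omega^{4i+1}$ with $3\le2i+1\le m$. For parity $1$, it is zero if $m$ is odd, and it is the Euler class $e_m$ times this algebra if $m$ is even. Under restriction to Levi subgroups, the $\omega^{4i+1}$ are additive and the Euler class is multiplicative.

For $\operatorname{Sp}_{2m}$, the cohomology is generated by Chern classes $\lambda_i$ and has Poincaré polynomial $\prod_{i\le m}(1+q^{2i})$. Restriction to $\operatorname{Sp}_{2m-2}$ is onto, with kernel $(\lambda_m)$.

**Lemma 5.1.** *In a trivial diagram, close all links except $x$. The connecting map of (3.2) for $x$ is a non-zero multiple of restriction between the compact duals.*

*Proof.* Work with the connected maximal compact subgroup, and remove the centre in the general linear case. The connecting map is linear over the cohomology ring of the compact dual. It is therefore a multiple of restriction. The multiple is non-zero precisely if the middle module $E$ of (3.2) has no cohomology in the top degree.

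The Eisenstein series in question has a pole with non-zero constant residue, so $E$ is the span of its Laurent coefficients. Take a Hecke operator whose eigenvalue on this family is non-constant and vanishes at the pole. It acts on $E$ surjectively and locally nilpotently. Top-degree cohomology is right exact and finite-dimensional, so it vanishes. ∎

**Proposition 5.2.**

1. *In parity $0$, the groups $C^*(\mathsf T_m)$ have the series $G=(1+t/q)/(1-\Omega)$.*
2. *The groups $C^*(\mathsf J_m)$ have the series $\Lambda/(1-\Omega)$.*
3. *In parity $1$, we have $C^*(\mathsf T_m)=0$ for odd $m$, and $\operatorname{cod}\mathsf T_m\ge\frac52m-2$ for even $m$.*

*Proof.* Let $\mathsf N_k\subseteq\mathsf T_k$ and $\mathsf E_k\subseteq\mathsf J_k$ be the submodules in which all links except the top one are closed. By Lemma 5.1, $C^*(\mathsf E_k)$ is the ideal $(\lambda_k)$. In parity $0$, $C^*(\mathsf N_k)$ is zero for even $k$, and for odd $k\geq3$ it is the ideal $(\omega^{2k-1})$ shifted by one. These groups have the series $\Lambda-1$ and $\Omega$, and each non-zero one is generated by a class of excess $0$.

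Leave the top link undecided, and apply (3.2) to the following links in turn until one is open. By Lemma 4.1, this filters $\mathsf T_m$, for $m\ge2$, with quotients
$$\mathsf N_k\times\mathsf T_{m-k},\qquad 2\le k\le m.\tag{5.1}$$
In the same way, $\mathsf J_m$ is filtered by the $\mathsf N_k\rtimes\mathsf J_{m-k}$ and by $\mathsf E_m$. Since $\mathsf T_1$ contributes $t/q$, the stated series are upper bounds.

For equality, it suffices that $C^*(\mathsf T_m)$ and $C^*(\mathsf J_m)$ surject onto $C^*$ of each step of the filtration. The smallest step is $\mathsf N_m$ or $\mathsf E_m$. Its generator lifts, because the upper bounds for the other quotients contain no term of excess $1$. By linearity over the cohomology of the compact dual, all its classes lift.

For the larger steps, the quotient map onto $\mathsf N_k\times\mathsf T_{m-k}$ extends to the constant term $\mathsf T_m\to\mathsf T_k\times\mathsf T_{m-k}$. We have just shown that $C^*(\mathsf T_k)\to C^*(\mathsf N_k)$ is onto, so the classes coming from this quotient lift. Descending induction on $k$ finishes the argument, and $\mathsf J_m$ is treated in the same way.

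In parity $1$, every graded piece with a block of odd size has zero cohomology. Now leave the top two links undecided. The first factors then have rank $k\ge3$, and only the block sizes $(k)$ and $(2,k-2)$ with $k$ even contribute to them. By Lemma 5.1, what remains is the ideal generated by $e_k\omega^{2k-3}$. It starts in codegree $3k-2\ge\frac52k$. The recursion ends with $\mathsf T_0$ or with $\mathsf T_2$, and $\operatorname{cod}\mathsf T_2=3$. ∎

**Corollary 5.3.** *If $s$ links are closed, then the corresponding submodule of $\mathsf T_m$ has $\operatorname{cod}\ge2m-1-2s$ in either parity. That of $\mathsf J_m$ has $\operatorname{cod}\ge2m-2s$.*

*Proof.* The case $s=0$ is Proposition 5.2. Close one more link and use (3.2). The quotient is induced from two factors, so by induction its lower bound is one less than that of the middle term. The bound for the submodule thus drops by at most $2$. ∎

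### 5.2 The gap at the origin

Let $\psi'$ be of type (i), (ii) or (iii) from Section 2.3. It has $\kappa\in\{2,4\}$ positive points, and we assume that they all exceed $h$. We call type (i) with $L(\frac12,\pi)=0$ *exceptional*.

Let $\mathsf J_h(\psi')$ be the module for the diagram $[2h+1]\oplus\psi'$ in which all non-trivial links are closed. In the exceptional case, close $x_1$ as well. Write $\Pi_h=\Pi_{[2h+1]\oplus\psi'}$ and $\ell_h=\ell([2h+1]\oplus\psi')$, so that $\ell_h=\ell_{h-1}+\kappa$.

**Lemma 5.4.** *Let $1\le r\le h$, with $r\ge2$ in the exceptional case. Let $\mathsf E\subseteq\mathsf J_r(\psi')$ be the submodule in which all links except $x_r$ are closed. Then $\operatorname{cod}\mathsf E\ge\ell_r+2r$ in types (i) and (ii), and $\operatorname{cod}\mathsf E\ge\ell_r+\min(2r,4)$ in type (iii).*

*Proof.* **Step 1.** We claim that each balanced member for $[2r+1]\oplus\psi'$ is a subquotient of $D\rtimes1_{\operatorname{Sp}_{2r}}$. Here $D$ is a product of discrete series $D_{a,a'}$ in which $a>0>a'$ are points of $\psi'$. This holds for every $r\geq0$.

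By [VZ, Theorem 6.16], the member is a Langlands quotient. In types (i) and (iii), the inducing data are $\chi_r,\dots,\chi_1$ and the pieces of $\psi'$ with positive centre. In type (ii), they are $\chi_r,\dots,\chi_1$ and a large discrete series of $\operatorname{Sp}_4(\mathbb R)$. The latter is a constituent of $D_{a,-b}\rtimes1$, where $a>b$ are the positive points of $\psi'$ [Mu].

So the member is the image of a long intertwining operator. Factor this operator by first moving the $\chi_j$ to the right of $D$ and then applying the long operator of $\operatorname{Sp}_{2r}$. All factors are holomorphic, by dominance or by Lemma 4.2. The long operator of $\operatorname{Sp}_{2r}$ has the trivial representation as its image, and the claim follows.

**Step 2.** Let $\Pi$ be the balanced part of $\Pi_{r-1}$. We show that the global operator $M(s)\colon\chi_s\rtimes\Pi\to\chi_{-s}\rtimes\Pi$ is holomorphic at $s=-r$. With $\psi'=\pi[d]$, the finite places contribute
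$$\frac{\zeta(s-r+1)}{\zeta(s+r)}\cdot\frac{L(s-\frac{d-1}2,\pi)}{L(s+\frac{d+1}2,\pi)}.$$
This has no pole at $s=-r$, by $\zeta(0)\neq0$, by (P3), and by our assumption in the exceptional case.

At infinity, Step 1 reduces us to $\chi_s\times D\rtimes1_{\operatorname{Sp}_{2r-2}}$. Moving $\chi_{\pm s}$ past $D$ is holomorphic by Lemma 4.2. The remaining operator acts on even homogeneous functions on $\mathbb R^{2r}\setminus\{0\}$, with kernel $|\omega(v,v')|^{s-r}$ for the symplectic form $\omega$. It can have poles only where $s-r$ is a negative odd integer, and $-2r$ is even.

**Step 3.** Let $E'\subseteq\mathsf E$ be the span of the Laurent coefficients at $s=r$ of the Eisenstein series induced from $\chi_s\otimes\Pi$. By the functional equation, this is also the span at $s=-r$. The two Klingen constant terms are therefore surjections
$$c_\pm\colon E'\to I_\pm=\chi_{\pm r}^+\rtimes\Pi.$$
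Step 2 gives $c_+=M\circ c_-$. Hence $\ker c_-\subseteq\ker c_+\subseteq\Pi_r$.

The numbers of inverted roots are $\kappa$ and $\kappa+2r-1$, and both parities are $0$. By (2.2),
$$C^j(I_+)=C^{j-\kappa-1}(\Pi),\qquad C^j(I_-)=C^{j-\kappa-2r}(\Pi).$$
So the Euler characteristic of $\ker c_+/\ker c_-$ is twice that of $\Pi$, up to sign. By Lemma 2.1, it has absolute value $2\cdot2^r$ in types (i) and (ii), and $6\cdot2^r$ in type (iii). The same lemma shows that this is possible only if $\ker c_+/\ker c_-$ contains the whole balanced part of $\Pi_r$.

In types (i) and (ii), it follows that $\mathsf E=E'\cong I_-$, and $\operatorname{cod}I_-\ge\ell_r+2r$. In type (iii), the other subquotients of $\mathsf E$ come from unbalanced members of $\Pi_r$ and $\Pi_{r-1}$. These have $R=\ell+4$, so they contribute only in codegrees at least $\ell_r+4$. ∎

**Proposition 5.5.** *The number $\operatorname{cod}\mathsf J_h(\psi')-\ell_h$ is at least $2h$ in type (ii) and in non-exceptional type (i). It is at least $2h-2$ in the exceptional case, and at least $\min(2h,4)$ in type (iii).*

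*Proof.* For $h=0$, and for $h=1$ in the exceptional case, this is Lemma 3.4. Otherwise, filter as in (5.1). The quotients are the module $\mathsf E$ of Lemma 5.4 with $r=h$, and modules $\mathsf N_k\rtimes\mathsf J_{h-k}(\psi')$ with $k\geq2$. In the exceptional case, $k<h$. The latter modules have $\kappa k=\ell_h-\ell_{h-k}$ inverted roots and parity $0$, and $\operatorname{cod}\mathsf N_k\ge2k$. The result follows by induction. ∎

## 6 Components and their excess

Cut the real line at every half-integer over which no arc passes. Apart from single trivial points, the resulting intervals of points are called *components*. We identify a component with its mirror image. It is *central* if it contains $0$, and its *rank* $m$ is its number of positive points. A central component is a diagram for $\operatorname{Sp}_{2m}$. A non-central one is a diagram for $\operatorname{GL}_m$, with the coefficients that arise when no root is inverted.

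**Proposition 6.1.** *Every non-zero class in $C^*$ of a component of rank $m$ has excess at least $6$ and at least $m/21$. If the component is non-central, the excess is at least $10$.*

**Standing assumption.** For the proof, fix a component and declare each non-trivial or special link open or closed. By (3.2), it suffices to bound the lowest excess $e$ of the resulting module $\mathsf F[T,U]$. We may assume that its cohomology is non-zero.

We use the following notation.

- $N$ is the number of positive non-trivial points.
- $b$ is the number of non-trivial blocks of positive centre.
- $\psi'$ is the sum of the non-trivial blocks with centre $0$.
- A *gap* is a maximal interval $I$ of positive trivial points. It is *inner* if $1\in I$ and $0$ is trivial, and *outer* otherwise. There are $g$ outer gaps.
- $s(I)$ is the number of special links $x_j$ with $j\in I$, and $s=\sum s(I)$.

Every gap has depth $\delta\geq1$, and $s(I)\le\delta$. By (P2), the inner gap has even depth.

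### 6.1 What the gaps contribute

Proposition 4.4, formula (2.2) and Lemma 3.4 for $S_0$ give
$$e\ge\ell+b-2N+\sum_I\big(\gamma(I)-2|I|\big).\tag{6.1}$$
For each gap, $\gamma(I)$ may be any of the following numbers that applies.

**(a)** $0$ for the inner gap, $1$ for an outer gap, and $|I|+1$ for a gap of odd depth. In the last case, $|I|$ is even. This follows from (2.3) on the graded pieces.

**(b)** $2|I|-1-2s(I)$ for an outer gap, by Corollary 5.3. If the depth is odd and $s(I)=0$, we may take $\frac52|I|-2$.

**(c)** $2|I|-2s(I)$ for the inner gap, in two situations. Either $\psi'$ is empty, or $\psi'$ has type (i) or (ii) and no piece outside $\psi'$ makes a link of $I$ special. This follows from Corollary 5.3 and Proposition 5.5.

**(d)** $\min(2|I|,4)$ for the inner gap, if $\psi'=\Delta[4]$ and $s(I)=0$.

In (b) and (c), an open special link splits off one more general linear factor and costs $1$, while a closed one costs $2$. If (b) or (c) applies to every gap, then
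$$e\ge\ell+b-2N-g-2s.\tag{6.2}$$

An inner gap of depth $2$ always satisfies the hypothesis of (c). Indeed, a non-empty $\psi'$ then accounts for both arcs over the gap, and by (P2) it has type (i) or (ii).

**Lemma 6.2.** *For every gap, we can choose $\gamma(I)\ge(2-\delta/2)|I|-s(I)$.*

*Proof.* For $\delta\ge3$, use (a). For $\delta=2$, use (b) or (c) if $|I|>s(I)$, and (a) otherwise. For $\delta=1$, the size $|I|$ is even and $s(I)\le1$. Use (a) if $|I|=2$, and (b) if $|I|\ge4$. ∎

### 6.2 What the pieces contribute

For a non-trivial piece $p=(\pi,c)$ of rank $\mu$ with $c\ge0$, put
$$H(p)=\sum_{i=1}^{u}\frac{w_i+\mu-2i-7}2,\qquad u=\lfloor\mu/2\rfloor .$$
Define $f(p)$ as follows.

- If $c>0$, start from $H(p)$. Subtract $2$ if $\mu$ is odd, and subtract $1$ if $p$ is special.
- If $c=0$ and $\mu$ is odd, put $f(p)=H(p)/2$.
- If $c=0$ and $\mu$ is even, put $f(p)=(H(p)+u/2)/2$.

**Lemma 6.3.** *We have $e\ge b+\sum_pf(p)$.*

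*Proof.* By (6.1) and Lemma 6.2,
$$e\ge b+\ell-\tfrac12\sum_I\delta(I)|I|-2N-s.$$
In (3.3), subtracting $\frac12\sum\delta(I)|I|$ lowers the weight of the non-zero trivial points to $\frac12$. Subtracting $2N$ lowers each $\operatorname{wt}(\alpha)$ by $4$, and costs a further $2$ for each piece of odd rank with $c>0$.

The $i$-th arc $\alpha$ of $p$ passes over $w_i-1$ points. Of these, $\mu-2i$ belong to $p$ and have weight $1$. The others have weight at least $\frac12$, except possibly an endpoint of $-\alpha$. In that case $\alpha$ also passes over $0$, whose weight is $1$. So the modified weight of $\alpha$ is at least the $i$-th term of $H(p)$. If $c=0$ and $\mu$ is even, the point $0$ adds another $\frac12$.

Pieces with $c>0$ occur twice in (3.3), and those with $c=0$ occur once. Finally, $s$ is at most the number of special pieces. ∎

**Lemma 6.4.** *We have $f(p)=2$ if $\pi=\Delta$, and $f(p)\ge4$ otherwise. We have $f(p)\ge6$ if $c>0$ and $\mu\ge3$, and also if $c=0$ and $\mu\ge8$ is even. In all cases, $w_1+1\le21f(p)$.*

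*Proof.* In rank 2, $H(p)=(w_1-7)/2$, and the claim follows from (P1) and (P3). For the five cases of higher rank in (P1), it is a direct check.

Let $\mu\geq3$ and $w_1\ge23$. Since $w_i\ge\mu-2i+1$, the $i$-th term of $H(p)$ is at least $\mu-2i-3$.

- For even $\mu$, the first term is at least $(\mu+14)/2$. The others add up to at least $-3$ if $\mu=4$, and to at least $-4$ in general. If $p$ is special, then $w_u\ge3$, which pays for the subtracted $1$. So $f(p)\ge6$ if $c>0$.
- For odd $\mu$, we have $w_1\ge24$. The first term is at least $(\mu+15)/2$. The others add up to $0$ if $\mu=3$, and to at least $-2$ in general. So $H(p)\ge8$.
- For even $\mu$ and $c=0$, all $w_i$ are even. Hence $2f(p)\ge(\mu+16)/2+\sum_{i\ge2}(\mu-2i-2)$. This is $8$ for $\mu=4$ and at least $12$ for $\mu\ge8$.

The same estimates give $f(p)\ge w_1/4-8$. Together with $f(p)\ge2$, this proves the last claim. ∎

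### 6.3 Proof of Proposition 6.1

The outermost arcs cover the component, so $m\le\sum_p(w_1+1)\le21e$. In what follows, pieces are counted up to mirror image.

**Central components.** Lemmas 6.3 and 6.4 give $e\ge6$, except in three cases.

*One piece of rank 2.* Here $\ell=w_1-1$, $N=2$ and $g\le1$. If $g=1$, then $c>\frac12$ and $b=1$. So (6.2) gives $e\ge w_1-5-2s$. This is at least $6$, because $s\leq1$, and $s=0$ for $w_1\le15$.

*One piece with $c=0$, of odd rank or rank 4.* Here $s=0$, $N=u$, $g\le u$ and $\ell=\sum w_i/2$. By (6.2), $e\ge\sum w_i/2-3u$. For $u=1$, this is at least $8$. For $u\ge2$, we have $w_1\ge24$, so it is at least $12+\binom u2-3u\ge6$.

*Two pieces with $\pi=\Delta$.* Here $s=0$, $N=4$ and $g\le3$. Each arc has weight at least $9$, so $\ell\ge18$. If $\psi'$ is empty or $\Delta[2]$, then (6.2) gives $e\ge7$. If $\psi'=\Delta[4]$, the only gap is the inner gap $[1,3]$, and (d) gives $e\ge18-8-2=8$.

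**Non-central components.** Here $b\ge1$ and $g\le N-1$, and there is no inner gap. Let $\operatorname{cr}$ be the number of crossings among the positive arcs, and $o$ the number of pieces of odd rank. Then (3.3) and (6.2) give
$$e\ge\sum_p\sum_i(w_i-6)-\operatorname{cr}-3o-2s+2.\tag{6.3}$$

*One piece of rank 2.* For $w_1\ge15$, (6.3) gives $e\ge11$. For $\Delta$, the gap has size $10$ and depth $1$. Taking $\gamma=23$ in (b) gives $e\ge11$.

*One piece of higher rank.* The cases listed in (P1) give $e\ge14$. Let $w_1\geq23$. In even rank, $\sum_{i\ge2}(w_i-6)-2s\ge-9$, so $e\ge10$. In odd rank, $s=0$ and $\sum_{i\ge2}(w_i-6)\ge-6$, so $e\ge11$.

*Between two and four pieces, all of rank 2.* If there are $v$ pieces, (6.3) gives $e\ge5v-\binom v2+2\ge11$.

*The remaining cases.* Use Lemmas 6.3 and 6.4. Five or more pieces give $e\ge11$, and two pieces of higher rank give $e\ge12$. A piece of higher rank and one of rank 2 lie in different blocks, so together they give $e\ge6+2+2$. ∎

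**Example 6.5.** The bound $6$ is attained. Take $n=7$ and the pieces $(\Delta,\pm\frac32)$, with arcs $\{7,-4\}$ and $\{4,-7\}$, and let all other points be trivial. There are no non-trivial or special links. Proposition 4.4 gives
$$\mathsf F_{\mathcal D}\cong\mathsf T_2\times(\Delta|\det|^{3/2})^+\rtimes\mathsf J_3,$$
where $\mathsf T_2$ belongs to the gap $\{5,6\}$ and has parity $1$. There are $9$ inverted roots, and the three factors start in codegrees $3$, $2$ and $6$. So $C^{20}(\mathsf F_{\mathcal D})\ne0$, in excess $6$.

## 7 Theorem C: The Poincaré series

Let $K_0$ be the series of the groups $C^*$ of all central components. Let $K$ be that of all non-central components, taken up to translation. Twisting by an integral power of $|\det|$ shows that their cohomology does not depend on their position.

In each rank, only finitely many components contribute, and their cohomology is finite-dimensional. By Proposition 6.1, $K_0\in q^6\mathbb Z[t][[q]]$ and $K\in q^{10}\mathbb Z[t][[q]]$. Example 6.5 shows that $t^7q^6$ occurs in $K_0$.

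Read an arbitrary diagram from $n$ downwards. It begins with a sequence of pairs, each consisting of a possibly empty gap of depth $0$ and a non-central component. It ends in one of two ways: with a trivial interval around $0$, or with a possibly empty gap of depth $0$ followed by a central component. Every such sequence comes from exactly one diagram.

No link joins two of these parts, and blocks in earlier parts have larger centres. So Lemma 4.1 applies with $T=U=\emptyset$ and $\nu_S'=\nu_S$. No root is inverted, and all parities are $0$. Hence $C^*(\mathsf F_{\mathcal D})$ is the tensor product of the groups $C^*$ of the parts. Summing over all diagrams and using Proposition 5.2, we obtain
$$\sum_{n,k}b_k(n)t^nq^k=\frac1{1-GK}\Big(\frac{\Lambda}{1-\Omega}+GK_0\Big).$$
Substituting $G=(1+t/q)/(1-\Omega)$ gives the formula. The trivial diagrams contribute $\Lambda/(1-\Omega)$. ∎

## 8 Theorem B: Rationality and growth

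Write $\Omega_k$ and $\Lambda_k$ for the coefficients of $q^k$, and put $p=1-t^2-t^3$. The coefficients of $\Lambda_k$ are eventually constant, and so are those of $\Omega_k$ in odd degrees. So $(1-t^2)\Lambda$ and $(1-t^2)\Omega$ lie in $\mathbb Z[t][[q]]$. Moreover,
$$(1-t^2)(1-\Omega_0)=p,\qquad\Omega\equiv\Omega_0+q^5\Omega_5\pmod{q^9}.$$

Multiply the numerator and the denominator in Theorem C by $1-t^2$. This gives
$$\sum_{n,k}b_k(n)t^nq^k=\frac{A}{p-q^5B}=\sum_{j\ge0}\frac{q^{5j}AB^j}{p^{j+1}}$$
with $A,B\in\mathbb Z[t][[q]]$. Modulo $q^4$, the series $A$ involves only $q^0$ and $q^2$, and $B$ involves only $q^0$. So the $j$-th term contributes to $q^k$ only if $k-5j$ is non-negative and different from $1$ and $3$. This proves the vanishing statement and the formula with denominator $p^{d+1}$.

For the lower bound, Theorem C shows that $\sum_nb_k(n)t^n$ is coefficientwise at least
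$$\Lambda_{k-5d}\,\Omega_5^{\,d}\,(1-\Omega_0)^{-d-1}.$$
The series $\Lambda_{k-5d}$ and $\Omega_5$ are non-zero, have non-negative coefficients and converge for $|t|<1$. So the pole at $t=1/\beta$ has order exactly $d+1$. The other two roots of $p$ have absolute value greater than $1$, and the asymptotic formula follows. ∎

## 9 Theorem A: The first five diagonals

Modulo $q^5$, the series in Theorem C equals $\Lambda/(1-\Omega_0)$, and all of it comes from trivial diagrams. We have
$$\Lambda\equiv\frac{1+t^2q^2+t^3q^4}{1-t}\pmod{q^5},\qquad\frac1{1-\Omega_0}=\frac{1-t^2}{1-t^2-t^3}.$$
Therefore
$$\sum_{n\geq0}\sum_{k\le4}b_k(n)t^nq^k=(1+t^2q^2+t^3q^4)\,\frac{1+t}{1-t^2-t^3},$$
and the last factor is $\sum a_nt^n$.

Finally, add the trivial points $\pm8$ to the diagram of Example 6.5. By Section 7, this tensors its cohomology with $C^1(\mathsf T_1)$. We obtain a non-zero class in $H_c^{21}(\mathcal A_8;\mathbb C)$, which is dual to $H^{51}(\operatorname{Sp}_{16}(\mathbb Z);\mathbb C)$, whose diagram contains $\Delta$. ∎
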